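\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,esint}
\usepackage[margin=2.2cm]{geometry}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{label=(\alph*),leftmargin=*}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{example}[theo]{Example}

\newcommand{\litem}[1]{\item\emph{#1}.\ }
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
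\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title[Special Lagrangian tori from collapse]{Special Lagrangian tori for collapsing Calabi--Yau manifolds\\ of arbitrary topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a version of the Strominger--Yau--Zaslow conjecture which involves no algebraic family, no polarization, and no bound on curvature or topology. Consider any sequence of compact Calabi--Yau $n$-folds which collapses in Lagrangian directions to an $n$-dimensional space $B$. We show that $B$ is a non-collapsed $\RCD(0,n)$ space and a manifold outside codimension two; for simply connected threefolds it is the $3$-sphere. The limit carries a weak affine connection. If its holonomy preserves no proper subspace and no line of bivectors, then almost all of the volume is fibered by tori which are special Lagrangian for the Ricci-flat metric. In dimension three it follows that Lagrangian collapse to a limit as regular as Kontsevich and Soibelman predict forces such a fibration, unless the limit is locally a product.
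\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Strominger, Yau and Zaslow \cite{SYZ} proposed that a Calabi--Yau manifold with a mirror is fibered by special Lagrangian tori. Gross and Wilson \cite{GW} and Kontsevich and Soibelman \cite{KS} turned this into a conjecture on collapsing Ricci-flat metrics. For a maximal degeneration of Calabi--Yau $n$-folds, scaled to unit diameter, it has two parts.
\begin{enumerate}[label=\textbf{\arabic*.},ref=\textbf{(\arabic*)}]
\litem{The base}\label{item:base} The metrics converge to a space $B$ which, outside a set of codimension two, is an affine $n$-manifold with a Monge--Amp\`ere metric. For simply connected threefolds, $B$ is a sphere.
\litem{The fibers}\label{item:fibers} Over the regular part of $B$, the collapse takes place along special Lagrangian tori.
\end{enumerate}

Fern\'andez de Bobadilla and Pe{\l}ka \cite{FP} established an asymptotic form of this picture for auxiliary K\"ahler forms. For the Ricci-flat forms, part \ref{item:fibers} is now known on almost all of the volume of every polarized maximal degeneration, by the work of Li \cite{Li-Fermat,Li} and Blum--Liu \cite{BL}. In these results the tori come from algebraic geometry: they are visible in the coordinates of a normal crossing model before any metric is chosen. On the Riemannian side, Zhang \cite{Zhang} found special Lagrangian fibrations in collapsed regions assuming a curvature bound, and Sun--Zhang \cite{SZ} described the collapse of K3 surfaces, whose curvature is controlled in $L^2$ by the Euler number.

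In this article we ask how much of the picture is forced by the collapse itself. The manifolds in our sequences may be pairwise non-diffeomorphic, and their K\"ahler classes are arbitrary. In such generality a lower Ricci bound says little: a collapsed Ricci limit need not have a single manifold point \cite{HNW}.
\smallskip

By a \emph{Calabi--Yau $n$-fold} we mean a compact connected K\"ahler manifold $(X,g,J,\omega)$ with a parallel $(n,0)$-form $\Omega$ of modulus one on unitary frames. Let $X_i$ be a sequence of them, of diameter one, and let $\nu_i$ be the normalized volume measures. After passing to a subsequence, $(X_i,\nu_i)$ converges in the measured Gromov--Hausdorff sense to a space $(B,\nu)$. There is an integer $\dim B$ such that the tangent cone at $\nu$-almost every point is $\R^{\dim B}$ \cite{CN}. A harmonic function $u$ on a ball of $B$ is, on each smaller ball, a uniform limit of harmonic functions $u^i$ defined on balls of $X_i$. We call these its \emph{harmonic lifts}.

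\begin{definition}\label{def:Lagrangian}
The convergence $X_i\to B$ is a \emph{Lagrangian collapse} if $\dim B=n$ and the Poisson brackets $\omega(\nabla u^i,\nabla v^i)$ of harmonic lifts tend to zero in $L^1_{\loc}$.
\end{definition}

This says only that, on average, the collapsing directions are Lagrangian. No fibration is assumed to exist. Polarized maximal degenerations are examples. Indeed, by \cite{Li,BL,LT} their metrics converge smoothly to semi-flat ones on local covers of a region of almost full volume. There, harmonic lifts converge to torus-invariant functions, and those commute.

Our first result concerns the base.

\begin{theo}\label{theo:base}
Let $X_i\to B$ be a Lagrangian collapse of Calabi--Yau $n$-folds.
\begin{enumerate}
\litem{Measure and curvature} The measure $\nu$ is a constant multiple of the Hausdorff measure $\cH^n$, and $(B,\cH^n)$ is an $\RCD(0,n)$ space.
\litem{Codimension two} Outside a closed set of Hausdorff dimension at most $n-2$, the space $B$ is a connected, orientable topological manifold.
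\litem{Threefolds} If $n=3$ then $B$ is a closed orientable topological $3$-manifold. If moreover the $X_i$ are simply connected, then $B$ is homeomorphic to $\mathbb{S}^3$.
\end{enumerate}
\end{theo}

The same holds for any collapse calibrated by a parallel form, for example for $G_2$-manifolds collapsing in coassociative directions; see Theorem \ref{theo:calibrated}.

To describe the fibers we need a substitute for the affine structure. We show in Proposition \ref{prop:A} that, along a subsequence which we fix from now on, there is a symmetric trace-free cubic form $A$ on $B$ such that
\begin{equation}\label{eq:A}
\Hess u^i(J\nabla v^i,J\nabla w^i)\rightharpoonup A(\nabla u,\nabla v,\nabla w)\quad\text{weakly in }L^2_{\loc}
\end{equation}
for all harmonic lifts. It defines a weak connection $D=\nabla+A$ on the tangent bundle of $B$, for which parallel subbundles make sense, see Definition \ref{def:parallel}. Over the regular locus of a maximal degeneration, $D$ is the flat connection of the action coordinates, cf.\ \cite{Hitchin}, so its holonomy is the monodromy of the torus fibration. We say that $D$ is \emph{irreducible} if $TB$ has no parallel subbundle of rank strictly between $0$ and $n$. The following is our main result.

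\begin{theo}\label{theo:fibers}
Let $X_i\to B$ be a Lagrangian collapse of Calabi--Yau $n$-folds, and assume that $D$ is irreducible. After passing to a subsequence, the following hold.
\begin{enumerate}
\litem{The fibers are tori of a single scale}\label{item:tori} There is a sequence $s_i\to0$, and for each $\epsilon>0$ there are sets $W_i^\epsilon\subseteq X_i$ with $\liminf\nu_i(W_i^\epsilon)\geq1-\epsilon$, with the following property. For any points $x_i\in W_i^\epsilon$, a subsequence of $(X_i,s_i^{-2}g,J,x_i)$ converges smoothly to the flat quotient of $\C^n$ by a lattice of full rank in $\imath\R^n$.
\litem{Special Lagrangian fibration}\label{item:special} Assume in addition that $\bigwedge^2TB$ has no parallel line subbundle; this is automatic if $n=3$. Then there are open sets $X_i^{\sm}\subseteq X_i$ with $\nu_i(X_i^{\sm})\to1$ which are smoothly fibered by tori, special Lagrangian for the Ricci-flat structure of $X_i$. For each $i$, all these tori have the same homology class and the same phase.
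\end{enumerate}
\end{theo}

Some hypothesis on the holonomy is necessary: complex tori admit Lagrangian collapses in which no $X_i$ contains any compact special Lagrangian, see Example \ref{ex:tori}. For threefolds, the hypothesis can be read off the metric of $B$ once $B$ is as regular as predicted. In this sense, \ref{item:base} implies \ref{item:fibers}.

\begin{cor}\label{cor:KS}
Let $X_i\to B$ be a Lagrangian collapse of Calabi--Yau threefolds. Assume that $B$ is a smooth Riemannian manifold outside a closed set $\Sigma$ of zero $2$-capacity, for instance of finite $\cH^1$-measure. Assume also that some point of $B\setminus\Sigma$ has no neighborhood isometric to the product of an interval and a surface. Then both conclusions of Theorem \ref{theo:fibers} hold.
\end{cor}

These results fall short of the whole picture in three respects. We do not prove that $B$ is smooth or that $D$ is flat, we do not construct singular fibers, and for reducible $D$ we obtain only the partial structure described in Theorem \ref{theo:lattice}.
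\smallskip

We now explain the method. The obstacle in Theorem \ref{theo:fibers} is that the fibers might shrink at several different rates. Then nothing bounds the curvature at the scale of a fiber. The Gibbons--Hawking ansatz with many centers suggests that the shortest circle could even degenerate along a set which becomes dense. So we cannot begin with a fibration, and we work with periods instead.

Fix scales $s_i\to0$. At most points, the rescaled manifolds converge to a product $\R^n\times K$. If $K$ is compact then it is a flat torus, possibly of dimension less than $n$. The Hamiltonian vector fields of harmonic functions identify its character group with a discrete subgroup $\Lambda$ of the tangent space of $B$, see Lemma \ref{lem:flat}. Each element of $\Lambda$ is approximately a period of a form built from $\Omega$. By the Stokes formula, the variation of this period is \emph{linear} in the Hessians of the harmonic functions, whatever happens at smaller scales, see Lemma \ref{lem:periods}. The Bochner formula bounds those Hessians in $L^2$. Hence the variations can be summed over distances much larger than $s_i$, and $\Lambda$ converges to a $D$-parallel field on $B$, see Proposition \ref{prop:parallel}. For a suitable choice of $s_i$ this field is nonzero, so by irreducibility it has full rank. The rescaled manifolds are then non-collapsed, and the curvature bound comes out as a conclusion. The same argument shows that the class of $\omega$ on the fibers spans a parallel line unless it vanishes. This removes the last obstruction to deforming the fibers to special Lagrangians, see Section \ref{sec:special}.

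The idea of rescaling at most points by a common factor is due to Kapovitch and Wilking \cite{KW}. Theorem \ref{theo:base} is proved in Section \ref{sec:calibrated}, where we show that the limit of $\Omega$ is a cycle on $B$ and deduce that $\Delta=\tr\Hess$. Brena and Gennaioli \cite{BG} also derive this identity from currents, for spaces whose measure is assumed to be Hausdorff. The topological conclusions then follow from \cite{KM,BPS,BBP}. For collapse along a fixed holomorphic fibration, the corresponding $\RCD$ property was proved by Sz\'ekelyhidi \cite{Sze}.

\section{Preliminaries on limit spaces}\label{sec:prelim}

We write $\imath=\sqrt{-1}$ and $\omega=\langle J\cdot,\cdot\rangle$, and we use the calculus of \cite{Gigli} on $\RCD$ spaces. We pass to subsequences without changing notation. All spaces below satisfy uniform doubling and Poincar\'e inequalities.

\subsection{Convergence of functions}
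Let $Y_i\to Y$ be a pointed measured Gromov--Hausdorff convergent sequence of $\RCD(0,m)$ spaces, for example of $m$-manifolds with $\Ric\geq0$ and normalized volume. We use weak and strong convergence of functions along such a sequence, and the following facts; see \cite{CC,AH17,AH18}.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C:Rellich} A uniformly bounded sequence which is bounded in $W^{1,p}_{\loc}$ for some $p>1$ has a subsequence converging strongly in $L^2_{\loc}$ to a function in $W^{1,p}_{\loc}$. If the differential of the limit is in $L^2_{\loc}$, then the limit is in $W^{1,2}_{\loc}$ \cite{GH}.
\item\label{C:lift} A Lipschitz function $f$ on $Y$ has \emph{lifts}: uniformly Lipschitz functions $f^i$ converging to $f$ locally uniformly and strongly in $W^{1,2}_{\loc}$. Their supports can be taken uniformly bounded if $f$ has compact support. Scalar products of gradients of lifts converge strongly in $L^2_{\loc}$.
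\item\label{C:harmonic} If $\Delta f=-\lambda f$ on a ball, then on each smaller ball $f$ has lifts with $\Delta f^i\to\Delta f$ in $L^2$, harmonic if $\lambda=0$. By the Bochner inequality their Hessians are bounded in $L^2_{\loc}$. Uniformly convergent harmonic functions are always lifts on smaller balls.
\end{enumerate}

\subsection{Harmonic charts}
Let $(B,\nu)$ be a compact limit of manifolds with $\Ric\geq0$, and let $k=\dim B\geq1$. Its tangent bundle has rank $k$. A \emph{chart} on a ball $U\subseteq B$ is a harmonic map $u$ to $\R^k$, defined on a larger concentric ball. It need not be injective. Its Gram matrix $G=(\langle\nabla u_a,\nabla u_b\rangle)$ is bounded and lies in $W^{1,2}(U)$. On the \emph{nondegenerate set} $\{\det G>0\}$ we write $G^{-1}=(G^{ab})$ and $E_a=\sum_bG^{ab}\nabla u_b$, so that $du_b(E_a)=\delta_{ab}$.

A chart on $B_r(x)$ is \emph{$\delta$-splitting} if $|\nabla u|\leq C(m)$ and $\fint_{B_r(x)}(|G-\mathrm{Id}|+r^2|\Hess u|^2)\leq\delta$. Such charts exist on all small balls centered at a point with tangent cone $\R^k$ \cite{CC}. By the density theorem, countably many nondegenerate sets cover almost all of $B$.

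We call a \emph{weight} a smooth, compactly supported function $f$ on the set of positive definite matrices, extended by zero. Let $w$ be a bounded function on the nondegenerate set. We say that $dw=\xi$ \emph{in the chart $u$} if for every weight $f$ we have
\[
f(G)w\in W^{1,2}_{\loc}(U)\quad\text{and}\quad d(f(G)w)=f(G)\,\xi+w\,d(f(G)).
\]
This notion obeys the Leibniz rule, as one sees by writing $f=f\tilde f$ with a second weight $\tilde f$.

\subsection{Non-collapsed spaces}
We use the following results.
\begin{enumerate}[label=(N\arabic*)]
\item\label{N:trace} If $\Delta f=\tr\Hess f$ for all test functions $f$ in the sense of \cite{Gigli}, then $(B,\nu)$ is an $\RCD(0,k)$ space \cite{BS}, and hence $\nu$ is a multiple of $\cH^k$ \cite{BGHZ}.
\item\label{N:regular} An $\RCD(0,k)$ space $(B,\cH^k)$ has \emph{no boundary} if no tangent cone is a half-space. In this case, for every small $\delta>0$ there is a connected open set $B^\delta$ which is a topological manifold and whose complement has dimension at most $k-2$. Locally uniformly in $x\in B^\delta$, all sufficiently small balls centered at $x$ carry $\delta$-splitting charts \cite{DPG,KM}.
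\item\label{N:orient} Such a space is orientable, in the sense that its manifold parts are, if it carries a nonzero bounded $k$-vector field $\tau$ with $\int\tau(df_1\wedge\dots\wedge df_k)\,d\cH^k=0$ for all Lipschitz $f_1,\dots,f_k$ \cite{BBP}. Absence of boundary and orientability pass to tangent cones \cite{BNS,BBP}.
\item\label{N:three} For $k=3$, the cross-section of an orientable tangent cone without boundary is homeomorphic to $\mathbb{S}^2$ \cite{BBP}. If all cross-sections are spheres, then $B$ is a topological manifold \cite[Theorem 1.8]{BPS}.
\end{enumerate}

The next lemma says that the degenerate sets of the charts do not disconnect $B$.

\begin{lemma}\label{lem:constant}
Let $(B,\cH^k)$ be an $\RCD(0,k)$ space without boundary, and let $w$ be a bounded function with $dw=0$ in every chart. Then $w$ is constant almost everywhere.
\end{lemma}
\begin{proof}
Such functions form an algebra closed under bounded pointwise limits, so we may assume that $w$ is the indicator function of a set $E$. Fix a weight $f$ equal to $1$ near the identity. For a $\delta$-splitting chart on $B_r(x)$ we have $|d(f(G)w)|\leq C|\Hess u|$. By the Poincar\'e inequality, the proportion of $B_r(x)$ occupied by $E$ is within $C\sqrt\delta$ of $0$ or of $1$. This proportion is continuous in $(x,r)$. Take $\delta$ small. As $B^\delta$ is connected, the same alternative holds for all $x\in B^\delta$ and all small $r$. We conclude by the density theorem.
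\end{proof}

\section{Calibrated collapse}\label{sec:calibrated}

Let $X_i$ be closed connected $m$-manifolds with $\Ric\geq0$ and diameter one, converging to $(B,\nu)$, and let $k=\dim B$. Let $\varphi_i$ be a parallel, possibly complex $k$-form on $X_i$, with $|\varphi_i(v_1,\dots,v_k)|\leq|v_1\wedge\dots\wedge v_k|$. We say that the convergence is \emph{calibrated} if for every chart $u$ and its harmonic lifts we have
\begin{equation}\label{eq:calibrated}
|\varphi_i(\nabla u^i_1,\dots,\nabla u^i_k)|^2\to\det G\quad\text{in }L^1_{\loc}.
\end{equation}

\begin{theo}\label{theo:calibrated}
For a calibrated convergence, all conclusions of Theorem \ref{theo:base} hold with $k$ in place of $n$.
\end{theo}

\subsection{The limit cycle}
For a chart $u$, the functions $\varphi_i(\nabla u_1^i,\dots,\nabla u_k^i)$ are bounded in $W^{1,2}$, because $\varphi_i$ is parallel. By \ref{C:Rellich} we may assume that they converge strongly, for a countable family of charts whose nondegenerate sets cover almost all of $B$.

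On a nondegenerate set, the differential of a Lipschitz function is a combination of $du_1,\dots,du_k$. Approximate the coefficients by piecewise constant ones. By \ref{C:lift}, the same relation holds approximately in $L^2$ for the lifts. It follows that there is a complex $k$-vector field $\tau$ on $B$ such that
\[
\varphi_i(\nabla f_1^i,\dots,\nabla f_k^i)\to\tau(df_1\wedge\dots\wedge df_k)\quad\text{strongly in }L^2
\]
for all Lipschitz functions and their lifts. By \eqref{eq:calibrated} we have $|\tau|=1$. For every chart, the function $j=\tau(du_1\wedge\dots\wedge du_k)$ lies in $W^{1,2}$ and satisfies $|j|^2=\det G$. Since $\varphi_i$ is coclosed, we get
\begin{equation}\label{eq:cycle}
\int_B\tau(df_1\wedge\dots\wedge df_k)\,d\nu=0.
\end{equation}
By density, one of the functions in \eqref{eq:cycle} may be taken in $W^{1,2}$.

\begin{lemma}\label{lem:trace}
Every test function $f$ satisfies $\Delta f=\tr\Hess f$. In every chart we have $\Im(\bar j\,dj)=0$ and $|dj|\leq C|\nabla u|^{k-1}|\Hess u|$.
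\end{lemma}
\begin{proof}
For a $1$-form $\xi$, let $\tau_a(\xi)$ be the value of $\tau$ on $du_1\wedge\dots\wedge du_k$ with $du_a$ replaced by $\xi$. Put $Z=\nabla f$ and $w_a=du_a(Z)\in W^{1,2}\cap L^\infty$. Let $h$ be Lipschitz with compact support in $U$. The form $dh\wedge du_1\wedge\dots\wedge du_k$ vanishes, since it has degree $k+1$. Contracting it with $Z$ gives $j\,dh(Z)=\sum_aw_a\tau_a(dh)$. By \eqref{eq:cycle} we have $\int\tau_a(d(hw_a))\,d\nu=0$, so
\[
\int j\,dh(Z)\,d\nu=-\int h\sum_a\tau_a(dw_a)\,d\nu .
\]
Integrate by parts on the left, and substitute $dw_a=\Hess f(\nabla u_a,\cdot)+\Hess u_a(Z,\cdot)$ on the right. This yields
\begin{equation}\label{eq:j}
dj(Z)+j\,\Delta f=j\tr\Hess f+\sum_a\tau_a(\Hess u_a(Z,\cdot)).
\end{equation}
The $k$-vector $\tau$ has top degree and norm one. Hence $\bar j$ times the last sum is the real number $\frac12d(\det G)(Z)=\Re(\bar j\,dj(Z))$. Multiply \eqref{eq:j} by $\bar j$. The real part gives $\Delta f=\tr\Hess f$ on the nondegenerate set, hence almost everywhere on $B$. The imaginary part gives $\Im(\bar j\,dj(Z))=0$. Gradients of test functions generate the tangent bundle, so $\Im(\bar j\,dj)=0$, and \eqref{eq:j} gives the bound on $|dj|$.
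\end{proof}

By \ref{N:trace}, the measure $\nu$ is a multiple of $\cH^k$, and $B$ is an $\RCD(0,k)$ space.

\subsection{Boundary and orientation}
\begin{lemma}\label{lem:boundary}
The space $B$ has no boundary.
\end{lemma}
\begin{proof}
Suppose that rescalings $B_l$ of $B$ converge to $\{y_k\geq0\}\subseteq\R^k$. Let $\zeta\geq0$ be a nonzero bump function supported in a small interior ball, and put $h(y)=-\int_{y_k}^\infty\zeta(y_1,\dots,y_{k-1},t)\,dt$. Then $h$ has compact support in the closed half-space, and $dy_1\wedge\dots\wedge dy_{k-1}\wedge dh=\zeta\,dy_1\wedge\dots\wedge dy_k$. Apply \eqref{eq:cycle} to lifts of $y_1,\dots,y_{k-1},h$ to $B_l$.

Away from $\supp\zeta$, the integrand tends to zero in $L^1$. On a ball around $\supp\zeta$, take harmonic lifts $u^l$ of $y$. Their Gram matrices tend to the identity, so by the Bochner inequality their Hessians tend to zero in $L^2_{\loc}$. By Lemma \ref{lem:trace} and the Poincar\'e inequality, the corresponding functions $j$ converge to a constant $c$ of modulus one. Thus the integrand tends to $c\zeta$, whose integral is not zero. This is a contradiction.
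\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:calibrated}]
Part (a) has been proved. The function $j^2/\det G$ does not depend on the chart, and by Lemma \ref{lem:trace} its differential is zero in every chart. By Lemma \ref{lem:constant} it is constant, so a constant multiple of $\tau$ is real. Part (b) now follows from \ref{N:regular} and \ref{N:orient}.

If $k=3$, then $B$ is a closed orientable manifold by \ref{N:orient} and \ref{N:three}. In particular it is locally contractible, so $\pi_1(X_i)$ surjects onto $\pi_1(B)$ for large $i$ \cite{SW}. The last assertion follows from the Poincar\'e conjecture, proved by Perelman.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:base}]
For a chart $u$, consider the Hermitian matrix
\begin{equation}\label{eq:H}
H_{ab}=\langle\nabla u^i_a,\nabla u^i_b\rangle+\imath\,\omega(\nabla u^i_a,\nabla u^i_b).
\end{equation}
We have $|\Omega(\nabla u_1^i,\dots,\nabla u_n^i)|^2=\det H$. In a Lagrangian collapse $H\to G$ strongly in $L^2$, so the convergence is calibrated by $\Omega$, and Theorem \ref{theo:calibrated} applies.
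\end{proof}

\section{The affine connection}\label{sec:connection}

From now on, $X_i\to B$ is a Lagrangian collapse. For a chart $u$, the Gram matrix of the $2n$ vector fields $\nabla u^i_a,J\nabla u^i_a$ converges strongly to $\operatorname{diag}(G,G)$. So over the nondegenerate set they form a frame, outside a set of small measure. We call it the \emph{frame of $u$}. The Hamiltonian fields $J\nabla u_a^i$ are divergence free.

\subsection{The cubic form}
\begin{prop}\label{prop:A}
After passing to a subsequence, there is a measurable, symmetric, trace-free cubic form $A$ on $B$ satisfying \eqref{eq:A}. Every harmonic function $u$ on a ball of $B$ satisfies, in the weak sense,
\begin{equation}\label{eq:Calabi}
\tfrac12\Delta|\nabla u|^2\geq|\Hess u|^2+|A(\nabla u,\cdot,\cdot)|^2.
\end{equation}
\end{prop}
\begin{proof}
Let $a_i(u,v,w)$ be the left-hand side of \eqref{eq:A}. It is bounded in $L^2_{\loc}$ and symmetric in $v,w$. As $J$ is parallel, we have
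\[
a_i(v,u,w)-a_i(u,v,w)=(J\nabla w^i)\big(\omega(\nabla u^i,\nabla v^i)\big).
\]
The right-hand side tends weakly to zero, by integration by parts. Hence any weak limit $a$ is symmetric in all three arguments. The expression $a_i$ is pointwise linear in $\nabla v^i$ and $\nabla w^i$. Arguing as in the construction of $\tau$, we see that $a$ is a tensor in $\nabla v$ and $\nabla w$, independent of their lifts. By symmetry the same holds for $u$. Thus it is enough to extract limits for countably many charts, and they define $A$.

The formula which expresses a Hessian through derivatives of scalar products of gradients shows that $\Hess u^i(\nabla v^i,\nabla w^i)\rightharpoonup\Hess u(\nabla v,\nabla w)$. Write the equation $\Delta u^i=0$ in the frame of a chart and pass to the limit. We get $\tr\Hess u+\tr A(\nabla u,\cdot,\cdot)=0$. The first term vanishes by Lemma \ref{lem:trace}, since $u$ agrees locally with a test function. So $A$ is trace free.

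Finally, we have $\frac12\Delta|\nabla u^i|^2=|\Hess u^i|^2$. Write $\Hess u^i$ in the same frame and keep only the two diagonal blocks. Inequality \eqref{eq:Calabi} follows by weak lower semicontinuity.
\end{proof}

Where $B$ is smooth, \eqref{eq:Calabi} reads $\Ric(\xi,\xi)\geq|A(\xi,\cdot,\cdot)|^2$. For Monge--Amp\`ere metrics, equality is a formula of Calabi \cite{Calabi}.

\subsection{Parallel fields}
Put $\langle D_\xi k,\cdot\rangle=\langle\nabla_\xi k,\cdot\rangle+A(\xi,k,\cdot)$. In terms of the components $k_b=du_b(k)$, the equation $Dk=0$ is
\begin{equation}\label{eq:Gamma}
dk_b=\sum_a\Gamma_{ba}k_a,\qquad\text{where }\ \Gamma_{ba}=\Hess u_b(\cdot,E_a)-A(\nabla u_b,\cdot,E_a).
\end{equation}
Note that $f(G)\Gamma_{ba}\in L^2$ for every weight $f$. We need the same equation for subspaces and subgroups.

Let $\cY$ be a standard Borel space with a Borel action of $\GL_n(\R)$. A \emph{$\cY$-field} $\sigma$ assigns to each chart $u$ a measurable map $\sigma_u$ from its nondegenerate set to $\cY$, in such a way that $\sigma_{u'}=M\sigma_u$ almost everywhere on overlaps, where $du'=M\,du$. For example, a subbundle of $TB$ is a field with values in a Grassmannian. For a function $\Psi$ on $\cY$, let $L_{ba}\Psi$ be its derivative along the elementary matrix with entry $1$ at position $(b,a)$. For a bounded Borel function $\Psi_0$ and $\kappa\in C_c^\infty(\GL_n(\R))$, put $\Psi_0*\kappa=\int\Psi_0(M\,\cdot)\kappa(M)\,dM$.

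\begin{definition}\label{def:parallel}
A $\cY$-field $\sigma$ is \emph{parallel} if, in every chart and for every $\Psi$ of the form $\Psi_0*\kappa$,
\begin{equation}\label{eq:parallel}
d\big(\Psi(\sigma_u)\big)=\sum_{a,b}(L_{ba}\Psi)(\sigma_u)\,\Gamma_{ba}.
\end{equation}
\end{definition}

If $\cY$ is a Grassmannian, then by approximation \eqref{eq:parallel} holds for all smooth $\Psi$. So this is the usual notion wherever the latter makes sense.

\begin{lemma}\label{lem:parallel}
Let $\sigma$ be a $\cY$-field.
\begin{enumerate}
\item\label{item:image} If $\sigma$ is parallel, then so is its image under any equivariant Borel map.
\item\label{item:01} If $\sigma$ is parallel and $\cY'\subseteq\cY$ is an invariant Borel set, then $\{\sigma\in\cY'\}$ has measure $0$ or $1$.
\item\label{item:algebra} Suppose that \eqref{eq:parallel} holds for all $\Psi$ in a $\GL_n(\R)$-invariant algebra of bounded Borel functions, which is stable under the $L_{ba}$ and contains a countable set separating points. Then $\sigma$ is parallel.
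\end{enumerate}
\end{lemma}
\begin{proof}
Part \ref{item:image} is immediate. Part \ref{item:01} follows from Lemma \ref{lem:constant}, applied to the indicator function of $\cY'$. For \ref{item:algebra}, consider the set of all $\Psi_0$ such that every $\Psi_0*\kappa$ satisfies \eqref{eq:parallel}. By integration over $M$, it contains the given algebra, and it contains the constants. It is closed under bounded pointwise limits, because $L_{ba}(\Psi_0*\kappa)=\Psi_0*\kappa'$ for some $\kappa'$ independent of $\Psi_0$. We conclude by the monotone class theorem.
\end{proof}

\section{The lattice of the fibers}\label{sec:lattice}

In this section we fix an arbitrary sequence $s=s_i\to0$, and attach to it a parallel field of subgroups of $TB$. A specific sequence is chosen only in Section \ref{sec:scale}.

Let $\cL$ be the Chabauty space of closed subgroups of $\R^n$, with all non-discrete subgroups identified to one point $*$. It is compact and metrizable. A sequence of discrete subgroups tends to $*$ exactly when their shortest nonzero vectors tend to zero. Given a discrete subgroup $\Lambda$ and a positive definite matrix $G$, let $K_\Lambda=\operatorname{Hom}(\Lambda,\mathbb{S}^1)$, with the flat metric in which the character $k\in\Lambda$ has eigenvalue $\sum G^{ab}k_ak_b$. In the Gromov--Hausdorff topology, $K_\Lambda$ depends continuously on $(\Lambda,G)$. For $G$ in a compact set, its diameter tends to infinity exactly when $\Lambda\to*$.

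\subsection{Flat models}
Fix a chart $u$ on $U$, and harmonic lifts on balls $U_i\subseteq X_i$. We usually omit the index $i$. Choose a maximal $s$-separated set $\{x_\alpha\}$ in $X_i$, called the \emph{net}, and a partition of unity $\rho_\alpha$ with $\supp\rho_\alpha\subseteq B_{2s}(x_\alpha)$ and $|d\rho_\alpha|\leq C/s$. With $H$ as in \eqref{eq:H}, put
\[
\hat H=\sum_\alpha\rho_\alpha\fint_{B_s(x_\alpha)}H,\qquad
e(x)=s^2\sum_{l\geq0}2^{-l}\fint_{B_{2^ls}(x)}\mathbf 1_{U_i}|\Hess u|^2 .
\]
We only consider points in a fixed smaller ball. There, the doubling and Poincar\'e inequalities give
\begin{equation}\label{eq:energy}
\int e\,d\nu_i\leq Cs^2,\qquad s|d\hat H|\leq C\sqrt e,\qquad \hat H\to G\text{ in }L^2,\qquad e(x')\leq C(R)\,e(x)\text{ if }d(x,x')\leq Rs.
\end{equation}
A sequence of points $x_i$ is \emph{good} if $e(x_i)\to0$ and $\hat H(x_i)$ tends to a real positive definite matrix $G_0$. In the next two subsections we use the rescaled metric $s^{-2}g$. We put $\tilde u=u/s$ and $V_b=J\nabla\tilde u_b$. The fields $V_b$ are bounded and divergence free. Around a good sequence we have
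\begin{equation}\label{eq:good}
\Hess\tilde u\to0,\qquad\nabla V_b\to0,\qquad H\to G_0\qquad\text{in }L^2_{\loc}.
\end{equation}
By \cite{CC}, a subsequence of the rescaled pointed manifolds converges to a metric measure product $\R^n\times K$, and $\tilde u-\tilde u(x_i)$ converges to linear coordinates on $\R^n$ with Gram matrix $G_0$.

\begin{lemma}\label{lem:flat}
Assume that $K$ is compact. After passing to a subsequence, $K$ is isometric to $K_\Lambda$ for a discrete subgroup $\Lambda\subseteq\R^n$. Each character $k\in\Lambda$ has circle-valued lifts $\exp(\imath\phi_k)$ with
\begin{equation}\label{eq:phi}
d\phi_k-\sum_{a,b}G_0^{ab}k_a\langle V_b,\cdot\rangle\to0\quad\text{in }L^2_{\loc}.
\end{equation}
\end{lemma}
\begin{proof}
Let $f$ be an eigenfunction of $K$, regarded as a function on $\R^n\times K$. Take lifts $f^i$ as in \ref{C:harmonic} on larger and larger balls. The functions $V_bf^i$ are bounded in $W^{1,2}_{\loc}$, so we may assume that they converge strongly. The limit does not depend on the lifts, and we denote it by $V_bf$. Using products of lifts, we extend $V_b$ as a derivation to polynomials in eigenfunctions.

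By \eqref{eq:good}, the brackets $[\nabla\tilde u_a,V_b]$ and $[V_a,V_b]$ tend to zero in $L^2_{\loc}$. All these fields are divergence free, and $\langle\nabla\tilde u_a,\nabla f^i\rangle\to0$. Integrating by parts, we see that $V_bf$ is a function on $K$. For compactly supported $\zeta$, two more integrations by parts give
\[
\int\langle\nabla(V_bf^i),\nabla\zeta\rangle=\int(V_b\zeta)\,\Delta f^i+O\Big(\int|\nabla V_b||\nabla f^i||\nabla\zeta|\Big).
\]
Hence $V_b$ preserves each eigenspace of $K$. The operators $V_b$ commute, because $[V_a,V_b]\to0$. They are skew-adjoint: integrate $V_b(f^ih^i)$ against a bump function of $\tilde u$, and use $V_b\tilde u_a\to0$. Finally, writing gradients in the frame of $u$, we get
\begin{equation}\label{eq:gradient}
|\nabla F|^2=\sum G_0^{ab}\,V_aF\,V_bF
\end{equation}
for every real polynomial $F$ in eigenfunctions.

Thus $L^2(K,\C)$ has a basis of eigenfunctions $\chi$ with $V_b\chi=\imath k_b\chi$ for some $k\in\R^n$. By \eqref{eq:gradient}, the function $|\chi|^2$ is constant, and two such functions with the same $k$ are proportional. Normalize $\chi_k$ to be $1$ at the base point, and let $\Lambda$ be the set of all $k$ which occur. By skew-adjointness, $\chi_k\bar\chi_l$ is orthogonal to $\chi_m$ unless $m=k-l$. So $\Lambda$ is a group, and $\chi_k\chi_l=\chi_{k+l}$. By \eqref{eq:gradient} the eigenvalue of $\chi_k$ is $\sum G_0^{ab}k_ak_b$, so $\Lambda$ is discrete.

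The resulting continuous map $K\to K_\Lambda$ is injective, because eigenfunctions separate points. It takes the measure of $K$ to a Haar measure, because $\int\chi_k=0$ for $k\neq0$; in particular it is onto. It preserves the Dirichlet form, hence the distance. Divide the lifts of $\chi_k$ by their moduli. Then \eqref{eq:phi} follows by evaluating on the frame of $u$.
\end{proof}

If $K$ is not compact we put $\Lambda=*$. We now attach approximations of $\Lambda$ to the points of the net. For $\epsilon\leq\frac1{10}$, an \emph{$\epsilon$-model} at $x_\alpha$ consists of a discrete subgroup $\Lambda^\alpha$ and a smooth map $\Theta$ from the rescaled ball of radius $1/\epsilon$ to $K_{\Lambda^\alpha}$, subject to the following conditions. They refer to the matrix $\Re\hat H(x_\alpha)$, which is required to be positive definite.
\begin{enumerate}[(i)]
\item The diameter of $K_{\Lambda^\alpha}$ is at most $\epsilon^{-1/2}$.
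\item The map $(\tilde u,\Theta)$ is an $\epsilon$-Gromov--Hausdorff approximation to a ball in $\R^n\times K_{\Lambda^\alpha}$.
\item For $k\in\Lambda^\alpha$, write $\Theta(\cdot)(k)=\exp(\imath\phi^\alpha_k)$. If $|k|\leq1/\epsilon$, the form in \eqref{eq:phi} has $L^2$-norm at most $\epsilon$, the measure being normalized on the unit ball.
\end{enumerate}
At each $x_\alpha$ choose a model whose $\epsilon$ is within $1/i$ of the infimum. If there is no model, put $\Lambda^\alpha=*$.

\begin{lemma}\label{lem:models}
Let $x_\alpha$ be a good sequence of net points with limit group $\Lambda$, and let $x_\beta$ be net points at a bounded rescaled distance from them. Then $\Lambda^\alpha$ and $\Lambda^\beta$ tend to $\Lambda$ in $\cL$. If $\Lambda\neq*$, the errors $\epsilon$ of both models tend to zero. If moreover $k\in\Lambda^\alpha$ and $k'\in\Lambda^\beta$ have the same limit, then on each fixed ball $d\phi^\alpha_k-d\phi^\beta_{k'}=dh$, where $h$ is real-valued and tends to zero uniformly.
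\end{lemma}
\begin{proof}
The sequence $x_\beta$ is good, with the same $G_0$, $K$ and $\Lambda$. Suppose that $K$ is not compact. Then conditions (i) and (ii) are incompatible for large $i$ if $\epsilon$ stays bounded below. If $\epsilon\to0$, they force the diameter of $K_{\Lambda^\alpha}$ to tend to infinity. So $\Lambda^\alpha\to*$.

Suppose that $K$ is compact. Lifts of a basis of $\Lambda$ give models with $\epsilon\to0$, so the errors of the chosen models tend to zero. By (ii), any limit $\Lambda'$ of $\Lambda^\alpha$ is discrete. For convergent $k$, the functions $\exp(\imath\phi_k^\alpha)$ subconverge locally uniformly, again by (ii). By (iii) the limits are functions on $K$, and are joint eigenvectors of the $V_b$. Hence $\Lambda'\subseteq\Lambda$, and the limits are constant multiples of the corresponding characters. By (ii) they separate the points of $K$, so $\Lambda'=\Lambda$. The same applies to $x_\beta$. Therefore $\exp(\imath\phi^\alpha_k-\imath\phi^\beta_{k'})$ is uniformly close to a constant, which gives the last assertion.
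\end{proof}

\subsection{Periods}
Lemma \ref{lem:models} shows that neighboring groups are close, but gives no rate. We get a rate by replacing the elements of $\Lambda^\alpha$ with periods.

Consider a good sequence $x_\alpha$ with $\Lambda\neq*$. Fix an even bump function $\varrho\geq0$ on $\R^n$, and let $y$ range over a bounded neighborhood of $\tilde u(x_\alpha)$. For $R$ large compared with this bound and with the diameter of $K$, the function $\varrho(\tilde u-y)$ on the ball $B_R(x_\alpha)$ has compact support. For an $n$-form $\gamma$ and a function $q$ on that ball, put
\[
I_y(\gamma)=\int\varrho(\tilde u-y)\,\gamma\wedge d\tilde u_1\wedge\dots\wedge d\tilde u_n,\qquad
[q]_y=\frac{\int\varrho(\tilde u-y)\,q}{\int\varrho(\tilde u-y)} .
\]
For large $i$, these do not change when we increase $R$ or move the center by a bounded amount. For $k\in\Lambda^\alpha$ we define its \emph{period} $p^\alpha(k,y)\in\R^n$ by
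\[
p_b^\alpha(k,y)=\Re\frac{\imath\,I_y(d\phi_k^\alpha\wedge\Omega_b)}{I_y(\Omega)},\qquad\text{where }\ \Omega_b=\iota_{\nabla\tilde u_b}\Omega .
\]
It is additive in $k$. With $E_a=\sum_bG_0^{ab}\nabla\tilde u_b$, put
\begin{equation}\label{eq:Q}
Q_{bac}=\Hess\tilde u_b(E_c,E_a)-\Hess\tilde u_b(JE_c,JE_a)+G_0^{ac}\sum_l\Hess\tilde u_b(JE_l,V_l).
\end{equation}

\begin{lemma}\label{lem:periods}
Let $k\in\Lambda^\alpha$ be bounded, and write $e=e(x_\alpha)$. The following hold uniformly in $y$.
\begin{enumerate}
\item\label{item:value} $p^\alpha(k,y)=k+o(1)$.
\item\label{item:overlap} If $x_\beta$ and $k'$ are as in Lemma \ref{lem:models}, then $p^\alpha(k,y)-p^\beta(k',y)=o(\sqrt e)$.
\item\label{item:derivative} $\partial p^\alpha_b(k,y)/\partial y_c=\sum_a[Q_{bac}]_y\,k_a+o(\sqrt e)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $d\tilde u$ for the wedge product of the $d\tilde u_a$. Let $\mu_c$ be the same product with $d\tilde u_c$ omitted, multiplied by $(-1)^{c-1}$. The Stokes formula gives
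\begin{equation}\label{eq:Stokes}
\frac{\partial}{\partial y_c}I_y(\gamma)=(-1)^n\int\varrho(\tilde u-y)\,d\gamma\wedge\mu_c .
\end{equation}
In particular $I_y(\Omega)$ does not depend on $y$. The density of $\Omega\wedge d\tilde u$ is a fixed multiple of $\Omega(\nabla\tilde u_1,\dots,\nabla\tilde u_n)$. By \eqref{eq:good} and the Poincar\'e inequality, this density is $L^2$-close to a constant whose modulus is bounded below. So $|I_y(\Omega)|$ is comparable to the volume of $B_R(x_\alpha)$. Since $\Omega$ is parallel, we have
\begin{equation}\label{eq:dOmega}
d\Omega_b(v_1,\dots,v_n)=\sum_l\Omega(v_1,\dots,Sv_l,\dots,v_n),\qquad\text{where }S=\Hess\tilde u_b .
\end{equation}
Hence $\fint_{B_R}|d\Omega_b|^2\leq Ce$.

For \ref{item:overlap}, let $h$ be as in Lemma \ref{lem:models}. The Stokes formula gives $I_y(dh\wedge\Omega_b)=-I_y(h\,d\Omega_b)$. The claim follows, since $h\to0$ uniformly.

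For \ref{item:value} and \ref{item:derivative}, we first compute the integrands at a point where $H=G_0$ and the form in \eqref{eq:phi} vanishes. After a linear change of $\tilde u$ we may assume that $G_0=\mathrm{Id}$. Then $E_a$ and $V_a=JE_a$ form an orthonormal basis, and $\Omega$ is a multiple of $dz_1\wedge\dots\wedge dz_n$, where $dz_a=\langle E_a,\cdot\rangle+\imath\langle V_a,\cdot\rangle$. For any $n$-form $\gamma$, the ratio of $\gamma\wedge d\tilde u$ to $\Omega\wedge d\tilde u$ is the ratio of the values of $\gamma$ and $\Omega$ on $(V_1,\dots,V_n)$. For $\gamma=\imath\,d\phi_k\wedge\Omega_b$ it equals $k_b$.

Next, for this $\gamma$ we have $(-1)^nd\gamma\wedge\mu_c=(\iota_{E_c}d\gamma)\wedge d\tilde u$ and $\iota_{E_c}d\gamma=\imath\,d\phi_k\wedge\iota_{E_c}d\Omega_b$. So the coefficient of $k_a$ in the ratio for $\iota_{E_c}d\gamma$ is
\[
\frac{\imath\,d\Omega_b(V_1,\dots,V_{a-1},E_c,V_{a+1},\dots,V_n)}{\Omega(V_1,\dots,V_n)}
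=dz_a(SE_c)-\imath\,\delta_{ac}\sum_ldz_l(SV_l)+\imath\,dz_a(SV_c),
\]
by \eqref{eq:dOmega}. Its real part is $S(E_c,E_a)+\delta_{ac}\sum_lS(V_l,V_l)-S(V_c,V_a)=Q_{bac}$.

At a general point, the integrand in \eqref{eq:Stokes} is linear in $S$. By \eqref{eq:good} and condition (iii), its coefficients differ from the ones just computed by terms which tend to zero in $L^2$. By the Cauchy--Schwarz inequality, the resulting error is $o(\sqrt e)$. This proves \ref{item:derivative}. Part \ref{item:value} follows in the same way from the first computation.
\end{proof}

\subsection{The limit field is parallel}
We return to the original metric. Let $\Lambda_i(x)=\Lambda^\alpha$, where $x_\alpha$ is a net point nearest to $x$.

\begin{prop}\label{prop:parallel}
After passing to a subsequence, there is a parallel $\cL$-field $\Lambda$ such that, for every chart $u$, the maps $\Lambda_i$ converge to $\Lambda_u$ in measure over the nondegenerate set.
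\end{prop}

Convergence in measure means here that $f(\Re\hat H)\Psi(\Lambda_i)\to f(G)\Psi(\Lambda_u)$ strongly in $L^2_{\loc}$, for every weight $f$ and every continuous function $\Psi$ on $\cL$.

\begin{proof}
\emph{Step 1: test functions.} For $h\in C_c^\infty(\R^n)$ put $S_h(\Lambda)=\sum_{k\in\Lambda}h(k)$. We consider functions
\begin{equation}\label{eq:test}
\Psi=\psi(S_{h_0},\dots,S_{h_m}),\qquad\Psi(*)=0,
\end{equation}
where $h_0\geq0$, $h_0(0)>0$, and $\psi$ is smooth and vanishes when its first argument exceeds some number $N$. A bound on $S_{h_0}$ bounds the shortest vector of $\Lambda$ from below, and hence bounds every $S_h$. So these functions are continuous on $\cL$, and they form an algebra as in Lemma \ref{lem:parallel}\ref{item:algebra}. Fix one of them, and fix a weight $f$.

\emph{Step 2: the cutoff.} Let $\vartheta$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a sequence $\delta=\delta_i\to0$, put
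\[
\eta=f(\Re\hat H)\,\eta'\eta'',\qquad\eta'=\vartheta(|\Im\hat H|/\delta),\qquad\eta''=\sum_{e(x_\alpha)\leq\delta}\rho_\alpha .
\]
By \eqref{eq:energy}, the set $\{\eta''\neq1\}$ has measure at most $Cs^2/\delta$, so $\int|d\eta''|^{3/2}\leq Cs^{1/2}/\delta$. The set $\{\eta'\neq1\}$ has measure at most $\delta^{-2}\|\Im\hat H\|_{L^2}^2$, and $\|d\eta'\|_{L^2}\leq C/\delta$. Recall that $\Im\hat H\to0$ in $L^2$. So if $\delta_i\to0$ slowly enough, then $\eta'\eta''\to1$ in measure, and by the H\"older inequality $d(\eta'\eta'')\to0$ in $L^{3/2}$.

Every sequence of points within distance $O(s)$ of $\supp\eta$ has a good subsequence. Arguing by contradiction, we see that the estimates of Lemmas \ref{lem:models} and \ref{lem:periods} hold uniformly on $\supp\eta$, as long as $S_{h_0}(\Lambda^\alpha)$ stays bounded. In them we may replace $G_0$ by the value of $\Re\hat H$ at the point in question.

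\emph{Step 3: gluing.} If $S_{h_0}(\Lambda^\alpha)>N+1$ or $\Lambda^\alpha=*$, put $\Psi^\alpha=0$. Otherwise define a function $\Psi^\alpha$ on $B_{2s}(x_\alpha)$ by formula \eqref{eq:test}, with each $S_h$ replaced by $\sum_kh(p^\alpha(k,\tilde u(x)))$. Here $k$ runs over the points of $\Lambda^\alpha$ in a fixed ball whose interior contains the supports of $h_0,\dots,h_m$. Put $\Psi_i=\sum_\alpha\rho_\alpha\Psi^\alpha$.

By Lemma \ref{lem:periods}\ref{item:value}, we have $\Psi_i-\Psi(\Lambda_i)\to0$ uniformly on $\supp\eta$. On overlaps we have $\Psi^\alpha-\Psi^\beta=o(\sqrt e)$. Indeed, if both are defined by periods, this is Lemma \ref{lem:periods}\ref{item:overlap}. If only one is, then its first argument exceeds $N$ by Lemma \ref{lem:models}, so both vanish. Since $\sum d\rho_\alpha=0$, the derivatives of the partition of unity contribute only $o(\sqrt e/s)$ to $d\Psi_i$. Now Lemma \ref{lem:periods}\ref{item:derivative} and the chain rule give, on $\supp\eta$,
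\begin{equation}\label{eq:dPsi}
d\Psi_i=\sum_{a,b,c}(L_{ba}\Psi)(\Lambda_i)\,[s^{-1}Q_{bac}]_{\tilde u(x)}\,du_c+o(\sqrt e/s).
\end{equation}
The function $s^{-1}Q_{bac}$ is the expression \eqref{eq:Q} formed with $u$ and the original metric. By \eqref{eq:energy}, the main term of \eqref{eq:dPsi} is bounded in $L^2$, and the error tends to zero in $L^2$.

\emph{Step 4: convergence.} The functions $\eta\Psi_i$ are therefore bounded in $W^{1,3/2}$. By \ref{C:Rellich} and a diagonal argument, they converge strongly for countable dense sets of $f$ and $\Psi$. As $\cL$ is compact and metrizable, $\Lambda_i$ converges in measure to a map $\Lambda_u$. The limit of $\eta\Psi_i$ is $f(G)\Psi(\Lambda_u)$.

\emph{Step 5: the differential.} We claim that the averaging in \eqref{eq:dPsi} does not affect weak limits. Let $q_i$ be bounded in $L^2$. Let $w_i$ be uniformly bounded and strongly convergent, and supported in $\supp\eta\cap\{S_{h_0}(\Lambda_i)\leq N\}$. The operator $q\mapsto[q]_{\tilde u(x)}$ has a kernel supported within distance $O(s)$ of the diagonal, and bounded by $C/\nu_i(B_s(x))$. The integral of this kernel in $x$ tends to $1$ uniformly, because $\varrho$ is even and the measure on $\R^n\times K$ is a product. By strong convergence, the mean oscillation of $w_i$ on balls of radius $O(s)$ tends to zero in $L^2$. So the adjoint operator changes $w_i$ by $o(1)$ in $L^2$, and $\int w_i([q_i]_{\tilde u(x)}-q_i)\,d\nu_i\to0$, as claimed.

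Pair $d(\eta\Psi_i)$ with $\nabla u_l$ and with a lift of a compactly supported Lipschitz function. The factors $\eta(L_{ba}\Psi)(\Lambda_i)$, $\hat H$ and $H$ converge strongly. So we may apply the claim, taking for $q_i$ the components of $\Hess u^i_b$ in the frame of $u$. By Proposition \ref{prop:A}, the first two terms of \eqref{eq:Q} give $\Gamma_{ba}(E_c)$ in the limit, and the third gives zero because $A$ is trace free. By Step 2, the term $\Psi_i\,d\eta$ gives $\Psi(\Lambda_u)\,d(f(G))$. Hence
\[
d\big(f(G)\Psi(\Lambda_u)\big)=f(G)\sum_{a,b}(L_{ba}\Psi)(\Lambda_u)\,\Gamma_{ba}+\Psi(\Lambda_u)\,d(f(G)).
\]
Indeed, the $\nabla u_l$ span the tangent bundle over the nondegenerate set, and both sides vanish almost everywhere outside it. The right-hand side is in $L^2$, so \eqref{eq:parallel} holds.

\emph{Step 6: change of chart.} Consider a sequence which is good for two charts $u$ and $u'$. If $K$ is compact for $u$, then the rescaled $u'$ converges to a Lipschitz harmonic map on $\R^n\times K$, that is, to a linear map $M$ of the first factor. Then $V'_a-\sum M_{ab}V_b\to0$, so the two groups satisfy $\Lambda'=M\Lambda$. By symmetry, $\Lambda=*$ if and only if $\Lambda'=*$. The matrix $M$ is determined by the averages of $\langle\nabla u'_a,\nabla u_b\rangle$ and $H$ over $B_s(x_i)$, and these converge in measure to the corresponding functions on $B$. Thus $\Lambda_{u'}=M\Lambda_u$, where $du'=M\,du$.

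It is therefore enough to extract a subsequence for countably many charts covering $B$. For any other chart, all subsequential limits are then the same. We get an $\cL$-field, which is parallel by Lemma \ref{lem:parallel}\ref{item:algebra}.
\end{proof}

\subsection{The choice of scale}\label{sec:scale}
The following theorem collects what we can prove with no assumption on $D$.

\begin{theo}\label{theo:lattice}
For every Lagrangian collapse, the scales $s_i\to0$ can be chosen so that the field $\Lambda$ of Proposition \ref{prop:parallel} consists almost everywhere of discrete subgroups of a constant rank $r\geq1$. Their spans form a parallel subbundle of $TB$ of rank $r$.
\end{theo}
\begin{proof}
Fix a $\delta$-splitting chart with $\delta$ small. Let $P_i$ be the set of points, in a smaller ball, at which the eigenvalues of $\Re\hat H$ lie in $(\frac12,2)$. Its measure is bounded below. Call $x\in P_i$ \emph{$t$-thick} if there is a point $z$ with $t/2<d(x,z)<t$ and $|u(z)-u(x)|<t/10$. Let $m_i(t)$ be the proportion of $t$-thick points in $P_i$.

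Consider a good sequence at a scale $s$, with limit $\R^n\times K$. If its points are $s$-thick, then $K$ is not a point. If they are not $2s$-thick, then the geodesic space $K$ has no point at distance $3/2$ from the base point, so it is compact.

For fixed $i$ we have $m_i(t)\to1$ as $t\to0$, because $du$ has a kernel at every point. On the other hand, almost every tangent cone of $B$ is $\R^n$. So if $t_i\to0$ slowly enough, then outside a set of measure $o(1)$ the blow-up limits at scale $t_i$ are $\R^n$, and hence $m_i(t_i)\to0$. Halving $t_i$ repeatedly, we find $s_i<t_i$ with
\[
m_i(s_i)\geq\tfrac12>m_i(2s_i).
\]
For this choice, the field $\Lambda$ is neither $\{0\}$ almost everywhere nor $*$ almost everywhere. The set $\{*\}$ and the sets of discrete subgroups of a given rank are invariant Borel subsets of $\cL$. The theorem follows from Lemma \ref{lem:parallel}\ref{item:01} and \ref{item:image}.
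\end{proof}

\section{Special Lagrangian tori}\label{sec:special}

\subsection{The fibers are tori}
\begin{proof}[Proof of Theorem \ref{theo:fibers}\ref{item:tori}]
Since $D$ is irreducible, we have $r=n$ in Theorem \ref{theo:lattice}. Fix $\epsilon>0$. Choose finitely many charts, a compact set of positive definite matrices and a compact set of full lattices. Let $W_i^\epsilon$ be the set of points at which, for one of these charts, $\Re\hat H$ and $\Lambda_i$ lie in those compact sets and $e+|\Im\hat H|\leq\delta_i$. Take the charts and the compact sets large enough, and let $\delta_i\to0$ slowly. Then $\liminf\nu_i(W_i^\epsilon)\geq1-\epsilon$ by Proposition \ref{prop:parallel}.

By Lemmas \ref{lem:flat} and \ref{lem:models}, any blow-up limit at points of $W_i^\epsilon$ is a flat manifold $\R^n\times K_\Lambda$ of dimension $2n$. By volume convergence \cite{Colding} and $\epsilon$-regularity for Einstein metrics \cite{Anderson}, the convergence is smooth. The parallel tensors $J$ and $\Omega$ subconverge too. The limits of the fields $\nabla\tilde u_b$ span the first factor, and the limits of $J\nabla\tilde u_b$ span the second. So the torus is Lagrangian.
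\end{proof}

\subsection{Two cohomological obstructions}
Let $x_\alpha$ be a net point at distance $O(s)$ from $W_i^\epsilon$. By smooth convergence, it lies in a tube $T^\alpha$ diffeomorphic to the product of a ball and a torus. The classes $[d\phi^\alpha_k]$ identify $\Lambda^\alpha\otimes\R=\R^n$ with $H^1(T^\alpha,\R)$. Thus the class of $\omega$ on $T^\alpha$ is a bivector $w^\alpha\in\bigwedge^2\R^n$. Let $\gamma^\alpha\in H_n(X_i,\Z)/\pm$ be the class of the torus. It does not depend on the chart.

\begin{prop}\label{prop:obstructions}
Under the assumptions of Theorem \ref{theo:fibers}\ref{item:special}, there are classes $\gamma_i$ such that, outside a set of measure $o(1)$, the nearest net point satisfies $w^\alpha=0$ and $\gamma^\alpha=\gamma_i$.
\end{prop}
\begin{proof}
Choose arbitrary subsets $C_i\subseteq H_n(X_i,\Z)/\pm$. Consider the manifold
\[
\cY=\{\text{full lattices in }\R^n\}\times\big(\mathbb{P}(\textstyle\bigwedge^2\R^n)\sqcup\{0\}\big)\times\{0,1\},
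\]
in which $\{0\}$ is isolated from the projective space. Put $\sigma^\alpha=(\Lambda^\alpha,\R w^\alpha,\mathbf 1_{C_i}(\gamma^\alpha))\in\cY$.

We repeat the proof of Proposition \ref{prop:parallel} with test functions $\Psi\in C_c^\infty(\cY)$. Fix a compact neighborhood of the projection of $\supp\Psi$ to the space of lattices. If $\Lambda^\alpha$ lies outside it, put $\Psi^\alpha=0$. Otherwise let $P^\alpha(x)\in\GL_n(\R)$ be the linear extension of $k\mapsto p^\alpha(k,\tilde u(x))$, and put $\Psi^\alpha(x)=\Psi(P^\alpha(x)\sigma^\alpha)$.

The tubes of neighboring net points have the same cohomology. This identification gives a matrix $M=\mathrm{Id}+o(1)$ with $\sigma^\beta=M\sigma^\alpha$ exactly. By Lemma \ref{lem:periods}\ref{item:overlap} we have $P^\beta M-P^\alpha=o(\sqrt e)$. Thus $\Psi^\alpha-\Psi^\beta=o(\sqrt e)$, and formula \eqref{eq:dPsi} holds as before. Steps 4--6 are unchanged, with the one-point compactification of $\cY$ in place of $\cL$. The limit avoids the point at infinity, since $\Lambda$ has full rank almost everywhere. So along a subsequence the $\sigma^\alpha$ converge in measure to a parallel $\cY$-field.

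By Lemma \ref{lem:parallel}, its second component is either a parallel line subbundle of $\bigwedge^2TB$, or zero almost everywhere. The first case is excluded by assumption. As $\{0\}$ is isolated, we get $w^\alpha=0$ outside a set of measure $o(1)$.

The third component is constant. So for any choice of the $C_i$, the measures of the sets $\{\gamma^\alpha\in C_i\}$ can accumulate only at $0$ and $1$. If the measure of the most frequent class did not tend to $1$, then a suitable union of classes would violate this.
\end{proof}

\subsection{Deforming the fibers}
The remaining step is the deformation argument of McLean \cite{McLean}, used in the same way as in \cite{Zhang,Li-Fermat}.

\begin{proof}[Proof of Theorem \ref{theo:fibers}\ref{item:special}]
If $n=3$, every bivector is decomposable. So a parallel line in $\bigwedge^2TB$ gives a parallel plane field, and the additional assumption follows from irreducibility.

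Fix $\epsilon>0$, and let $x_i\in W_i^\epsilon$ lie outside the exceptional set of Proposition \ref{prop:obstructions}. Identify large rescaled tubes around $x_i$ with a fixed tube in the flat limit $\R^n\times K_\Lambda$. Choose a sign for $\gamma_i$, and multiply $\Omega$ by a unit constant so that $\int_{\gamma_i}\Omega>0$. Then $\omega$ and $\Im\Omega$ are exact on the tubes, and they converge smoothly to the flat forms.

For $y$ in a large ball of $\R^n$, consider graphs of small $1$-forms $\xi$ over the torus $\{y\}\times K_\Lambda$. Pulling back $(\omega,\Im\Omega)$ to the graph defines a smooth map from the $C^{1,1/2}$ forms $\xi$ orthogonal to the harmonic ones to pairs of \emph{exact} $C^{0,1/2}$ forms. For the flat structure this map vanishes at $\xi=0$, and its linearization is $\xi\mapsto(\pm d\xi,\pm d{*}\xi)$, which is an isomorphism. By the implicit function theorem, for large $i$ the map has a unique small zero $\xi_i(y)$. These zeros are smooth, depend smoothly on $y$, and tend to zero with all derivatives. Their graphs are special Lagrangian tori in the class $\gamma_i$, which fiber a neighborhood of $x_i$.

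Keep those tori which meet $B_{s_i}(x_i)$, and do this for all admissible $x_i$. Suppose that tori coming from two different points meet. Then in a common blow-up limit both are small graphs over flat fibers, so they coincide by uniqueness. Hence the union of all these tori is an open set, and they are the fibers of a locally trivial fibration of it. The measure of this set is at least $1-\epsilon-o(1)$. We conclude by letting $\epsilon$ tend to zero slowly with $i$.
\end{proof}

\subsection{Threefolds with a regular limit}
\begin{proof}[Proof of Corollary \ref{cor:KS}]
We show that $D$ is irreducible. Near each point of $B\setminus\Sigma$ there are harmonic coordinates. So \eqref{eq:Calabi} gives $\Ric(\xi,\xi)\geq|A(\xi,\cdot,\cdot)|^2$ almost everywhere, and $A$ is locally bounded on $B\setminus\Sigma$.

Suppose that $D$ is reducible. The normal of a $D$-parallel plane field is parallel for $\nabla-A$. So in any case there is a line field which is parallel for one of $\nabla\pm A$. It is locally Lipschitz on $B\setminus\Sigma$. Let $\xi$ be a local unit section, and write
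\[
A(\xi,\cdot,\cdot)=\begin{pmatrix}c&v^{\top}\\ v&S\end{pmatrix}\quad\text{on }\R\xi\oplus\xi^\perp,\qquad\text{so that }\tr S=-c .
\]
Then $\nabla\xi=\mp(v\ \ S)$. Hence $|\nabla\xi|^2=|v|^2+|S|^2$, $\tr((\nabla\xi)^2)=|S|^2$ and $(\dvg\xi)^2=c^2$. The vector field $Y=\nabla_\xi\xi-(\dvg\xi)\xi$ does not depend on the sign of $\xi$, and $|Y|\leq C|\nabla\xi|$. The Ricci identity gives, in the weak sense,
\[
\dvg Y=\Ric(\xi,\xi)+\tr((\nabla\xi)^2)-(\dvg\xi)^2\geq(c^2+2|v|^2+|S|^2)+|S|^2-c^2=2|\nabla\xi|^2 .
\]
Test this with $\zeta^2$, where $\zeta$ is Lipschitz with compact support in $B\setminus\Sigma$. We get $\int\zeta^2|\nabla\xi|^2\leq C\int|d\zeta|^2$. As $B$ is compact and $\Sigma$ has zero capacity, we may let $\zeta\to1$ with $\int|d\zeta|^2\to0$. Thus $\nabla\xi=0$, and every point of $B\setminus\Sigma$ has a product neighborhood. This contradicts the assumption.
\end{proof}

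\section{Dependence on the choices and hypotheses}\label{sec:choices}

Theorem \ref{theo:base} involves no choices. The proof of Theorem \ref{theo:fibers} uses the following ones.
\begin{enumerate}[label=\textbf{\arabic*.}]
\item The subsequence defining $A$. Once it is fixed, $A$ and $D$ do not depend on the charts or their lifts. In Corollary \ref{cor:KS}, the connection is irreducible for every such subsequence.
\item The scales $s_i$. In Theorem \ref{theo:fibers} they are determined up to a bounded factor, being comparable with the injectivity radius on $W_i^\epsilon$.
\item The nets, the models and the further subsequences. These are auxiliary. In particular, Theorem \ref{theo:fibers}\ref{item:special} holds along the whole sequence defining $A$, since every subsequence has a further one along which it holds.
\end{enumerate}

The assumption on the holonomy cannot be dropped.

\begin{example}[Complex tori]\label{ex:tori}
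Let $n\geq2$. Let $X_i$ be the quotient of $\C^n$ by a very general, sufficiently small perturbation of the lattice $\Z^n+\imath s_i\Z^n$, where $s_i\to0$. After normalizing the diameter, this is a Lagrangian collapse to a flat torus, with $A=0$. In a basis of the lattice, $\omega$ is a very general $2$-form. So $\gamma\wedge\omega\neq0$ for every nonzero rational class $\gamma\in H^n(X_i)$. The Poincar\'e dual of a compact special Lagrangian submanifold would be a nonzero rational class annihilated by $\omega$. Hence $X_i$ contains no such submanifold.
\end{example}

\begin{thebibliography}{BGHZ}
\bibitem[AH17]{AH17} L.~Ambrosio and S.~Honda, \emph{New stability results for sequences of metric measure spaces with uniform Ricci bounds from below}, in: Measure theory in non-smooth spaces, De Gruyter Open, 2017.
\bibitem[AH18]{AH18} L.~Ambrosio and S.~Honda, \emph{Local spectral convergence in $\RCD^*(K,N)$ spaces}, Nonlinear Anal. \textbf{177} (2018).
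\bibitem[And]{Anderson} M.~Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. \textbf{102} (1990).
\bibitem[BBP]{BBP} C.~Brena, E.~Bru\`e and A.~Pigati, \emph{Lower Ricci curvature bounds and the orientability of spaces}, arXiv:2412.19288.
\bibitem[BG]{BG} C.~Brena and L.~Gennaioli, \emph{Improvement of the dimension bound for unweighted RCD spaces}, arXiv:2608.30684.
\bibitem[BGHZ]{BGHZ} C.~Brena, N.~Gigli, S.~Honda and X.~Zhu, \emph{Weakly non-collapsed RCD spaces are strongly non-collapsed}, J. Reine Angew. Math. \textbf{794} (2023).
\bibitem[BL]{BL} H.~Blum and Y.~Liu, \emph{Valuative independence for Calabi--Yau varieties}, arXiv:2604.27890.
\bibitem[BNS]{BNS} E.~Bru\`e, A.~Naber and D.~Semola, \emph{Boundary regularity and stability for spaces with Ricci bounded below}, Invent. Math. \textbf{228} (2022).
\bibitem[BPS]{BPS} E.~Bru\`e, A.~Pigati and D.~Semola, \emph{Topological regularity and stability of noncollapsed spaces with Ricci curvature bounded below}, arXiv:2405.03839.
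\bibitem[BS]{BS} E.~Bru\`e and D.~Semola, \emph{Constancy of the dimension for $\RCD(K,N)$ spaces via regularity of Lagrangian flows}, Comm. Pure Appl. Math. \textbf{73} (2020).
\bibitem[Cal]{Calabi} E.~Calabi, \emph{Improper affine hyperspheres of convex type and a generalization of a theorem by K.~J\"orgens}, Michigan Math. J. \textbf{5} (1958).
\bibitem[CC]{CC} J.~Cheeger and T.~Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. \textbf{144} (1996); \emph{On the structure of spaces with Ricci curvature bounded below I--III}, J. Differential Geom. \textbf{46} (1997) and \textbf{54} (2000).
\bibitem[CN]{CN} T.~Colding and A.~Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. \textbf{176} (2012).
\bibitem[Col]{Colding} T.~Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. \textbf{145} (1997).
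\bibitem[DPG]{DPG} G.~De Philippis and N.~Gigli, \emph{Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. \textbf{5} (2018).
\bibitem[FP]{FP} J.~Fern\'andez de Bobadilla and T.~Pe{\l}ka, \emph{Fibrations by Lagrangian tori for maximal Calabi--Yau degenerations and beyond}, arXiv:2312.13248.
\bibitem[GH]{GH} N.~Gigli and B.-X.~Han, \emph{Independence on $p$ of weak upper gradients on RCD spaces}, J. Funct. Anal. \textbf{271} (2016).
\bibitem[Gig]{Gigli} N.~Gigli, \emph{Nonsmooth differential geometry}, Mem. Amer. Math. Soc. \textbf{251} (2018).
\bibitem[GW]{GW} M.~Gross and P.~M.~H.~Wilson, \emph{Large complex structure limits of K3 surfaces}, J. Differential Geom. \textbf{55} (2000).
\bibitem[Hit]{Hitchin} N.~Hitchin, \emph{The moduli space of special Lagrangian submanifolds}, Ann. Scuola Norm. Sup. Pisa \textbf{25} (1997).
\bibitem[HNW]{HNW} E.~Hupp, A.~Naber and K.-H.~Wang, \emph{Lower Ricci curvature and nonexistence of manifold structure}, Geom. Topol. \textbf{29} (2025).
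\bibitem[KM]{KM} V.~Kapovitch and A.~Mondino, \emph{On the topology and the boundary of $N$-dimensional $\RCD(K,N)$ spaces}, Geom. Topol. \textbf{25} (2021).
\bibitem[KS]{KS} M.~Kontsevich and Y.~Soibelman, \emph{Homological mirror symmetry and torus fibrations}, in: Symplectic geometry and mirror symmetry, World Scientific, 2001.
\bibitem[KW]{KW} V.~Kapovitch and B.~Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.
\bibitem[Li22]{Li-Fermat} Y.~Li, \emph{Strominger--Yau--Zaslow conjecture for Calabi--Yau hypersurfaces in the Fermat family}, Acta Math. \textbf{229} (2022).
\bibitem[Li26]{Li} Y.~Li, \emph{Valuative independence and metric SYZ conjecture}, arXiv:2605.00516.
\bibitem[LT]{LT} Y.~Li and V.~Tosatti, \emph{Diameter bounds for degenerating Calabi--Yau metrics}, J. Differential Geom. \textbf{127} (2024).
\bibitem[McL]{McLean} R.~McLean, \emph{Deformations of calibrated submanifolds}, Comm. Anal. Geom. \textbf{6} (1998).
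\bibitem[SW]{SW} C.~Sormani and G.~Wei, \emph{Hausdorff convergence and universal covers}, Trans. Amer. Math. Soc. \textbf{353} (2001).
\bibitem[SYZ]{SYZ} A.~Strominger, S.-T.~Yau and E.~Zaslow, \emph{Mirror symmetry is $T$-duality}, Nuclear Phys. B \textbf{479} (1996).
\bibitem[SZ]{SZ} S.~Sun and R.~Zhang, \emph{Collapsing geometry of hyperk\"ahler $4$-manifolds and applications}, Acta Math. \textbf{232} (2024).
\bibitem[Sz\'e]{Sze} G.~Sz\'ekelyhidi, \emph{Gromov--Hausdorff limits of collapsing Calabi--Yau fibrations}, arXiv:2505.14939.
\bibitem[Zha]{Zhang} Y.~Zhang, \emph{Collapsing of Calabi--Yau manifolds and special Lagrangian submanifolds}, arXiv:0911.1028.
\end{thebibliography}

\end{document}
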